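# The universality problem for forbidden subgraphs is undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cherlin, Shelah and Shi asked whether an algorithm can decide, given a finite set of finite connected graphs, if there is a universal countable graph omitting them as subgraphs. We show that no such algorithm exists. The problem is $\Pi^1_1$-complete, for both strong and weak universality. We also show that the existence of a generic graph is $\Pi^0_3$-complete, and that the joint embedding property is $\Pi^0_1$-complete when disconnected subgraphs may be forbidden. The proofs use a reduction from arbitrary relational structures to uncoloured graphs, which answers a question of Cherlin and Shi.

## 1. Introduction

All graphs and structures in this paper are countable. For a finite set $\mathcal D$ of finite graphs, let $\operatorname{Forb}(\mathcal D)$ be the class of graphs containing no member of $\mathcal D$ as a subgraph, induced or not. A member of this class is *strongly universal* if it contains every member as an induced subgraph. It is *weakly universal* if it contains every member as a subgraph. It is *generic* if its isomorphism class is comeagre among the members with vertex set $\mathbb N$.

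The central question about universal graphs with forbidden subgraphs is the Effectivity Problem of Cherlin, Shelah and Shi [CSS], restated in [Ch, CS2].

> Is there an algorithm that decides, for a finite set $\mathcal D$ of finite connected graphs, whether $\operatorname{Forb}(\mathcal D)$ has a universal member?

### Previous results

For a single forbidden graph the answer is known in several cases. A 2-connected graph allows a universal graph exactly when it is complete (Füredi and Komjáth [FK]). A tree does so exactly when it is a path or a near-path (Cherlin and Tallgren [CT], Cherlin and Shelah [CS1]). For finite sets, [CSS] gives a model-theoretic criterion and shows that homomorphism-closed sets allow universal graphs. The problem is decidable when $\mathcal D$ contains a star (see [CS2]).

On the negative side, Cherlin [Ch] proved undecidability for forbidden *induced* subgraphs. Braunfeld [B] did the same for the joint embedding property (JEP). Forbidding induced subgraphs can force edges to be present, which forbidding subgraphs cannot do. For forbidden subgraphs both problems remained open; the one about JEP is posed in [CSS, after Example 6] and [B, Question 2].

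Cherlin and Shi [CSh] reduced the universality problem for relational structures to graphs with a vertex 2-colouring. They left open whether it reduces to ordinary graphs, and whether any of these problems is decidable.

Panagiotopoulos and Tent [PT], and independently Krawczyk and Kubiś [KK], showed that a class with a strongly universal member has a generic member. By [PT] the converse fails, and there is no generic $C_4$-free graph.

### New results

Completeness is always with respect to computable many-one reductions.

**Theorem 1.** *From a computable tree $T\subseteq\mathbb N^{<\mathbb N}$ one can compute a finite set $\mathcal D_T$ of finite connected graphs such that:*

- *if $T$ has no infinite branch, then $\operatorname{Forb}(\mathcal D_T)$ has a strongly universal member;*
- *if $T$ has an infinite branch, then $\operatorname{Forb}(\mathcal D_T)$ has no weakly universal member.*

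*Both versions of the Effectivity Problem are $\Pi^1_1$-complete. In particular, they are undecidable.*

**Theorem 2.**

*(a) For finite sets $\mathcal D$ of finite connected graphs, the existence of a generic member of $\operatorname{Forb}(\mathcal D)$ is $\Pi^0_3$-complete.*

*(b) For finite sets $\mathcal D$ of finite graphs, JEP for $\operatorname{Forb}(\mathcal D)$ is $\Pi^0_1$-complete.*

The reduction to uncoloured graphs is Theorem 4 below.

Question 2 of [PT] asks for an amalgamation property characterizing universality, as the weak amalgamation property (WAP) characterizes genericity. The usual amalgamation properties use finitely many quantifiers over finite structures and embeddings, so they are arithmetical conditions on $\mathcal D$. By Theorem 1, no property of this form characterizes universality. In Section 6 we also answer Question 3 of [PT]: there is a generic $C_k$-free graph for every odd $k\ge5$.

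The proof has two parts. First, we represent runs of a nondeterministic counter machine by relational structures. Forbidden substructures force two runs that start at the same element to coincide. The counters are bare paths and cycles, which have only countably many shapes, so only the machine's choices can obstruct universality. Second, we code structures by graphs, storing all information in the neighbourhoods of an independent set of vertices. Incomplete pieces of coding gadgets then carry only finitely much information over any finite set.

## 2. Preliminaries

Languages are finite and relational, without nullary symbols. Structures may be empty, but forbidden structures are nonempty. An *atom* of $M$ is a statement $R(a_1,\dots,a_k)$ true in $M$. A structure is *connected* if the graph joining elements that occur in a common atom is connected. The union $M\cup N$ has the elements and the atoms of both structures.

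A *weak embedding* is an injective homomorphism. A *strong embedding* is an isomorphism onto an induced substructure. For a finite set $\mathcal C$ of finite structures, $\operatorname{Forb}(\mathcal C)$ is the class of structures into which no member of $\mathcal C$ weakly embeds.

Fix such a class $\mathcal K$, of structures or of graphs, and fix one of the two notions of embedding. The following definitions and Lemma 3 apply to either notion.

A *pointed member* is a pair $(M,\bar a)$, where $M\in\mathcal K$ and $\bar a$ is a finite tuple of distinct elements. Embeddings of pointed members send tuple to tuple. Two pointed members are *compatible* if they embed in a common pointed member.

A common extension can be cut down to the union of the two images. Hence compatibility of finite pointed members is decidable, uniformly in $\mathcal C$. By compactness, two pointed members are compatible if every finite pointed substructure of one is compatible with every finite pointed substructure of the other.

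- $\mathcal K$ has *JEP* if any two members, pointed by the empty tuple, are compatible.
- A finite pointed member is *settled* if any two finite pointed members in which it embeds are compatible.
- $\mathcal K$ has *WAP* if every finite pointed member embeds in a settled one.
- A *splitting tree* is a family $(B_s)_{s\in2^{<\mathbb N}}$ of finite pointed members such that $B_s$ embeds in both $B_{s0}$ and $B_{s1}$, and these two are incompatible.

For strong embeddings, JEP and WAP are the usual properties of the class of finite members. We use the following special case of [KT, Theorem 2.5]; see also [PT, §2].

**Fact.** *Let $\mathcal D$ consist of finite connected graphs with at least two vertices. Then $\operatorname{Forb}(\mathcal D)$ has a generic member if and only if it has WAP for strong embeddings.*

The next lemma combines the type-counting criterion of [CSS, Theorem 2] with the tree argument of [PT]. We include a proof to cover both notions of embedding.

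**Lemma 3.** *If $\mathcal K$ has JEP, the following are equivalent, and they imply WAP.*

1. *$\mathcal K$ has a universal member.*
2. *The pointed members can be divided into countably many classes, each consisting of pairwise compatible members.*
3. *There is no splitting tree.*

*Proof.* For (1)⇒(2), embed each member in the universal one and classify by the image of the tuple. For (2)⇒(3), the direct limits along the branches of a splitting tree are $2^{\aleph_0}$ pairwise incompatible pointed members. If WAP fails, some finite pointed member has no settled extension, and repeated splitting above it gives a splitting tree.

It remains to prove (3)⇒(1). Let $\operatorname{tp}(M,\bar a)$ be the set of isomorphism classes of finite pointed members that embed in $(M,\bar a)$. Call $M$ *closed* if, for every $\bar a$, each finite pointed member compatible with $(M,\bar a)$ embeds in it. Every member embeds in a closed one: build a countable chain that treats each tuple and each finite pointed member at some stage, amalgamating whenever possible.

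The definitions and compactness give three facts.

- An embedding from a closed member preserves types.
- Pointed members with the same type are compatible.
- If $p\ne q$ are types of $n$-tuples in closed members, then some element of $p$ is incompatible with some element of $q$.

Suppose that, for some $n$, the $n$-tuples of closed members have uncountably many types. Call a finite pointed member *large* if it belongs to uncountably many of these types. Only countably many of the types contain an element that is not large. So large members exist, and each large $B$ lies in two distinct types consisting entirely of large members. Types are directed under embedding, so the third fact gives two incompatible large extensions of $B$. Iterating gives a splitting tree, contrary to (3).

Thus closed members realize only countably many types. Using the first two facts, build a chain of closed members whose union $U$ has this property: whenever $N$ is closed and $\operatorname{tp}(N,\bar b)=\operatorname{tp}(U,\bar a)$, for every $c\in N\setminus\bar b$ there is $d\in U$ with
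$$\operatorname{tp}(N,\bar bc)=\operatorname{tp}(U,\bar ad).$$
This is possible because there are only countably many requirements, one for each tuple and type, and each is met by one amalgamation.

By JEP, the empty tuple has the same type in all closed members and in $U$. We can therefore map any closed member into $U$ one element at a time, preserving types. The resulting map is an embedding, so $U$ is universal. ∎

If the forbidden structures are connected, disjoint union gives JEP. Condition (3) then shows that both versions of universality are $\Pi^1_1$. Since finite compatibility is decidable, WAP is $\Pi^0_3$ and JEP is $\Pi^0_1$. This proves all the upper bounds in Theorems 1 and 2.

## 3. Coding structures by uncoloured graphs

**Theorem 4.** *From a finite set $\mathcal C$ of finite relational structures one can compute a finite set $\mathcal D$ of finite graphs, connected if all members of $\mathcal C$ are connected, such that $\mathcal K=\operatorname{Forb}(\mathcal C)$ and $\mathcal G=\operatorname{Forb}(\mathcal D)$ satisfy the following.*

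*(a) $\mathcal K$ has JEP for weak embeddings if and only if $\mathcal G$ has JEP for strong embeddings.*

*(b) The following are equivalent: $\mathcal K$ has a weakly universal member; $\mathcal G$ has a weakly universal member; $\mathcal G$ has a strongly universal member.*

*(c) $\mathcal K$ has WAP for weak embeddings if and only if $\mathcal G$ has WAP for strong embeddings.*

Strong universality for $\mathcal K$ reduces to graphs as well. Add a symbol $R'$ for each $R$, and forbid $R$ and $R'$ from holding on the same tuple. Expanding structures by complements shows that the new class has a weakly universal member exactly when $\mathcal K$ has a strongly universal one. Thus Theorem 4 answers the reduction question of [CSh].

### 3.1. The construction

We may work with structures whose atoms have distinct entries. To arrange this, replace each relation symbol by one symbol for each equality pattern of its arguments. This changes neither embeddings nor connectedness. Let $r\ge1$ bound the arities.

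Let $J$ consist of $0$ and the pairs $(R,i)$ with $1\le i\le\operatorname{arity}(R)$. Choose finite, connected, triangle-free, non-bipartite graphs $H_j$, for $j\in J$, with no homomorphism $H_j\to H_{j'}$ when $j\ne j'$.

Such graphs exist by Erdős's theorem on graphs of large girth and chromatic number [E]. Choose them successively, each with chromatic number and girth greater than the orders of all earlier ones. Chromatic number excludes a homomorphism from a later graph to an earlier one. The image of an earlier graph in a later one would be a forest, which is also impossible. Suitable graphs can therefore be found by exhaustive search. Fix a root in each $H_j$.

The *link* of a vertex $x$ in a graph $G$ is the graph induced on its neighbours. Write
$$x\to_j w$$
if some homomorphism from $H_j$ to the link of $x$ sends the root to $w$. Call $x$ *principal* if $x\to_jw$ for some $j$ and $w$.

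Define a structure $\Phi(G)$ on the principal vertices. For distinct $x_1,\dots,x_k$, put
$$R(x_1,\dots,x_k)\iff \text{there is } w \text{ with } x_i\to_{(R,i)}w \text{ for all } i.$$
A weak embedding $G\to G'$ restricts to a weak embedding $\Phi(G)\to\Phi(G')$.

Let $\mathcal G$ be the class of graphs satisfying:

- **(G1)** No two principal vertices are adjacent.
- **(G2)** Every vertex has at most $r$ principal neighbours.
- **(G3)** $\Phi(G)\in\mathcal K$.

This class is closed under subgraphs. A statement $x\to_jw$ is witnessed by a connected subgraph that contains $x$ and $w$ and has at most $|H_j|+1$ vertices. Hence any failure of (G1)–(G3) occurs in a subgraph with at most $b$ vertices, where $b$ is computable from $\mathcal C$ and the language. For (G1) and (G2) this subgraph can be taken connected. The same holds for (G3) when the members of $\mathcal C$ are connected.

Let $\mathcal D$ consist of the graphs on at most $b$ vertices that are not in $\mathcal G$, keeping only the connected ones when all members of $\mathcal C$ are connected. Then $\mathcal D$ is computable and $\mathcal G=\operatorname{Forb}(\mathcal D)$. The one-vertex graph belongs to $\mathcal G$, so it is not in $\mathcal D$.

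Given a structure $M$, build a graph $\Lambda(M)$ as follows. Start with the elements of $M$ as an independent set, and add the following pairwise disjoint gadgets.

- For each $x\in M$, add a copy of $H_0$ and join $x$ to all its vertices.
- For each atom $R(x_1,\dots,x_k)$, add copies of $H_{(R,1)},\dots,H_{(R,k)}$ with their roots identified. Join $x_i$ to all vertices of the $i$th copy.

**Lemma 5.** *We have $\Phi(\Lambda(M))=M$. If $M\in\mathcal K$, then $\Lambda(M)\in\mathcal G$.*

*Proof.* Every element of $M$ is principal. The gadgets are triangle-free, so the link of a gadget vertex is the union of two independent sets, one in the gadget and one in $M$. This link is bipartite, so the vertex is not principal. Conditions (G1) and (G2) follow.

Every atom of $M$ holds in $\Phi(\Lambda(M))$. Conversely, suppose $x_i\to_{(R,i)}w$ for all $i$. The link of $x_i$ is the disjoint union of the copies joined to $x_i$. By the choice of the $H_j$, the copy containing $w$ is a copy of $H_{(R,i)}$. So the unique gadget containing $w$ belongs to an $R$-atom whose $i$th entry is $x_i$ for every $i$. ∎

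### 3.2. Gluing

Let $G\in\mathcal G$. A finite set $A$ of vertices is *full* if it contains every principal neighbour of each of its vertices. By (G1) and (G2), adding the principal neighbours to a set of $n$ vertices gives its least full superset, which has size at most $(r+1)n$.

The *profile* of an enumerated full set $A$ consists of:

- the induced graph on $A$;
- the set of vertices of $A$ that are principal in $G$;
- the set of quadruples $(x,j,Y,p)$, where $x\in A$, $j\in J$, $Y\subseteq V(H_j)$, and $p$ is a partial map from $Y$ to $A$ that extends to a homomorphism from $H_j[Y]$ to the link of $x$ in $G$.

We compare profiles using the enumerations. For each value of $|A|$ there are finitely many profiles. The empty set is full and has just one profile.

**Lemma 6.** *Let $G_1,G_2\in\mathcal G$ have vertex sets $V_1,V_2$ and sets of principal vertices $P_1,P_2$. Suppose that*

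- *$V_1\cap V_2=A\cup(P_1\cap P_2)$, where $A$ is full in both graphs and has the same profile in both;*
- *$\Phi(G_1)\cup\Phi(G_2)\in\mathcal K$.*

*Then $G=G_1\cup G_2$ belongs to $\mathcal G$, both $G_i$ are induced subgraphs of $G$, and $\Phi(G)=\Phi(G_1)\cup\Phi(G_2)$.*

*Proof.* Put $P=P_1\cup P_2$. The two graphs agree on which vertices of $A$ are principal, so $P\cap V_i=P_i$. We start with two observations.

(i) *Every edge of $G$ inside $V_1\cap V_2$ lies inside $A$.* By (G1), one endpoint lies in $A$. The other lies in $A$ or is principal, and so lies in $A$ by fullness. Since the two graphs agree on $A$, it follows that each $G_i$ is induced in $G$.

(ii) *If $u\in V_i$, then every neighbour of $u$ in $P$ is a principal neighbour of $u$ in $G_i$.* This is clear if $u$ lies in only one of the two graphs. If $u\in A$, it follows from fullness and the agreement on $A$. If $u\in P_1\cap P_2$, there is no such neighbour, by (G1).

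**Claim.** If $x\to_jw$ in $G$ and $x,w\in V_i$, then $x\to_jw$ in $G_i$.

Assume $i=1$, and let $h$ be a homomorphism witnessing $x\to_jw$ in $G$.

If $x\notin V_2$, then $x$ has the same link in $G$ and in $G_1$.

If $x\in(V_1\cap V_2)\setminus A$, then by (i) its link avoids $V_1\cap V_2$. There are no edges between $V_1\setminus V_2$ and $V_2\setminus V_1$. The image of $h$ is connected and contains $w$, so it lies in $V_1$.

Finally, suppose $x\in A$. Put $Y=h^{-1}(V_2)$, and let $p$ be the restriction of $h$ to $h^{-1}(A)$. Then $h|_Y$ shows that $(x,j,Y,p)$ belongs to the profile of $A$ in $G_2$. Hence $p$ extends to a homomorphism $h'$ from $H_j[Y]$ to the link of $x$ in $G_1$.

Define $h''$ to be $h'$ on $Y$ and $h$ elsewhere. By (i), the image of $h$ meets $V_1\cap V_2$ only in $A$, so $h''$ agrees with $h$ on all of $h^{-1}(V_1)$. Every edge of $H_j$ lies inside $h^{-1}(V_1)$ or inside $Y$. Thus $h''$ is a homomorphism into the link of $x$ in $G_1$. It sends the root to $w$, which proves the claim.

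If $x\to_jw$ in $G$, then $xw$ is an edge of some $G_i$, so the claim gives $x\in P_i$. The principal vertices of $G$ are therefore exactly those in $P$. Now (ii) gives (G1) and (G2).

Suppose $w\in V_i$ witnesses an atom $R(x_1,\dots,x_k)$ of $\Phi(G)$. By (ii), all its entries lie in $V_i$. By the claim, the atom holds in $\Phi(G_i)$. Hence $\Phi(G)=\Phi(G_1)\cup\Phi(G_2)$, and (G3) follows. ∎

**Corollary 7.**

*(a) For $i=1,2$, let $\bar a_i$ enumerate a full set in $G_i\in\mathcal G$, and let $\bar b_i$ be its subtuple of principal vertices. If the profiles agree and the $(\Phi(G_i),\bar b_i)$ are weakly compatible in $\mathcal K$, then the $(G_i,\bar a_i)$ are strongly compatible in $\mathcal G$.*

*(b) Let $G\in\mathcal G$ and $M\in\mathcal K$, and suppose inclusion is a weak embedding $\Phi(G)\to M$. Then $G$ is an induced subgraph of some $G'\in\mathcal G$ with $\Phi(G')\cong M$ over $\Phi(G)$. If $G$ and $M$ are finite, so is $G'$.*

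*Proof.* For (a), identify the principal vertices with their images in a common weak extension. Identify the corresponding non-principal entries of $\bar a_1$ and $\bar a_2$, and keep all other vertices distinct. Then apply Lemma 6.

For (b), apply Lemma 6 with $A=\varnothing$ to $G$ and a copy of $\Lambda(M)$ that meets $G$ exactly in the elements of $\Phi(G)$. ∎

### 3.3. Proof of Theorem 4

(a) The forward direction is Corollary 7(a) with empty tuples. Conversely, given $M_1,M_2\in\mathcal K$, jointly embed $\Lambda(M_1)$ and $\Lambda(M_2)$ and apply $\Phi$.

(b) If $W$ is weakly universal in $\mathcal G$, then $\Phi(W)$ is weakly universal in $\mathcal K$, by Lemma 5.

Now suppose $U$ is weakly universal in $\mathcal K$. By (a), $\mathcal G$ has JEP for strong embeddings. Given a pointed member $(G,\bar a)$, extend $\bar a$ to an enumeration of a full set $A$, and choose a weak embedding $\Phi(G)\to U$. Record the length of $\bar a$, the profile of $A$, and the image in $U$ of the tuple of principal vertices of $A$.

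There are countably many possibilities for these data. By Corollary 7(a), pointed graphs with the same data are strongly compatible. Lemma 3 gives a strongly universal member of $\mathcal G$, which is also weakly universal.

(c) Suppose $\mathcal K$ has WAP for weak embeddings, and let $(G,\bar a)$ be a finite pointed member of $\mathcal G$. In strong extensions of $G$, the least full superset of $\bar a$ can only grow, and its size is bounded. Pass to a finite extension after which this set $A$ cannot grow. The induced graph on $A$ is now fixed, and the other two parts of its profile can only grow. Pass to a further finite extension after which the profile cannot change.

Let $\bar b$ enumerate the principal vertices of $A$. By WAP and Corollary 7(b), there is a further finite extension $G'$ such that $(\Phi(G'),\bar b)$ is settled for weak embeddings. By Corollary 7(a), $(G',\bar a)$ is settled for strong embeddings.

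Conversely, suppose $\mathcal G$ has WAP for strong embeddings. Given a finite pointed member $(M,\bar b)$ of $\mathcal K$, extend $(\Lambda(M),\bar b)$ to a settled $(G,\bar b)$. By Corollary 7(b), any two finite weak extensions of $(\Phi(G),\bar b)$ arise by applying $\Phi$ to finite strong extensions of $(G,\bar b)$. Those graphs are compatible, so the two structures are weakly compatible. Thus $(\Phi(G),\bar b)$ is a settled weak extension of $(M,\bar b)$. ∎

## 4. Structures from counter machines

In this section, embeddings and compatibility are weak.

A *machine* $\mathcal M$ has finitely many states, a start state $q_0$, counters numbered $0,\dots,k-1$, and finitely many instructions. An instruction $\delta=(p,q,i,\mathrm{op})$ passes from state $p$ to state $q$ and applies one of four operations to counter $i$:

- **inc** adds one;
- **dec** requires a positive value and subtracts one;
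- **zero** requires the value zero and changes nothing;
- **skip** changes nothing.

Several instructions may be applicable at once. A *configuration* consists of a state and counter values in $\mathbb N\cup\{\infty\}$, where $\infty\pm1=\infty$. A *run* is a finite or infinite sequence of instructions that can be executed from some configuration. A *computation* is a run from state $q_0$ with all counters zero. Two sequences are *incomparable* if neither is an initial segment of the other.

### 4.1. The class $\mathcal K(\mathcal M)$

The language has a binary symbol $I$ and a $(2k+2)$-ary symbol $T_\delta$ for each instruction $\delta$. Atoms may have repeated entries. In any structure, we define *labels*, *moves*, *successors* and *zeros* by the following rules.

- An atom $I(x,c)$ gives $x$ the label $(q_0;c,\dots,c)$ and makes $c$ a zero.
- For $\delta=(p,q,i,\mathrm{op})$, an atom $T_\delta(x,\bar c,y,\bar d)$ is a *move from $x$ to $y$*. It gives $x$ the label $(p;\bar c)$ and gives $y$ the label $(q;\bar d)$.
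- If $\mathrm{op}$ is inc, this atom makes $d_i$ a successor of $c_i$. If it is dec, the atom makes $c_i$ a successor of $d_i$. If it is zero, the atom makes $c_i$ a zero.

An element is a *node* if it has a label, and a *cell* if it occurs in a label. Let $\mathcal K(\mathcal M)$ be the class of structures satisfying:

- **(K1)** In each move as above, $c_j=d_j$ unless $j=i$ and $\mathrm{op}$ is inc or dec.
- **(K2)** No element is both a node and a cell.
- **(K3)** Each node has only one label, and there is at most one move from it.
- **(K4)** Each cell has at most one successor and at most one predecessor. A zero has no predecessor.

Every violation is witnessed by one atom, or by two atoms sharing an element. Violations are preserved by weak embeddings. Hence $\mathcal K(\mathcal M)=\operatorname{Forb}(\mathcal C)$ for a finite set $\mathcal C$ of finite connected structures, computable from $\mathcal M$.

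Work in a member of this class. A cell has *value* $n$ if it is reached from a zero by $n$ successor steps, and value $\infty$ if there is no such $n$. By (K4), values are well defined, passing to a successor adds one to the value, and the cells of value $0$ are exactly the zeros. Each label thus determines a configuration.

Starting at a node $x$, follow the moves for as long as possible. The resulting sequence of nodes is the *trajectory* of $x$, and the sequence of instructions is its *trace*. By (K1), (K3) and (K4), the trace is a run, and its successive configurations are those given by the labels on the trajectory. If $I(x,c)$ holds, the trace of $x$ is a computation.

### 4.2. Compatibility

The *record* of an element lists whether it is a node, a cell or a zero, together with its labels, the moves from it, its successors and its predecessors. The *hull* of a tuple $\bar a$ is the least set containing $\bar a$ and every element mentioned in the record of one of its elements. The *diagram* of $\bar a$ is its hull, with $\bar a$ distinguished and with the records of all its elements, computed in the whole structure.

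**Lemma 8.** *Pointed members with isomorphic diagrams are compatible. A common extension is obtained by identifying the two hulls along the isomorphism and taking the union.*

*Proof.* Let the structures be $N_1,N_2$, meeting exactly in their common hull $X$. Condition (K1) concerns single atoms, so it holds in the union. Each item of a record is supplied by a single atom. Hence the record of an element in the union is the union of its records in the two structures.

For an element of $X$, these two records agree. Any other element belongs to only one structure. Conditions (K2)–(K4) concern individual records, so they hold in the union. ∎

**Lemma 9.** *If $\mathcal M$ has only countably many infinite runs, then $\mathcal K(\mathcal M)$ has a weakly universal member.*

*Proof.* By Lemmas 3 and 8, it suffices to show that finite tuples have only countably many diagrams up to isomorphism. Entries of a tuple $\bar a$ that are neither nodes nor cells have empty records, so we need only describe the cells and nodes of the hull.

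Mark the finitely many cells that are entries of $\bar a$ or occur in labels of entries of $\bar a$. A move keeps each cell of a label within its component of the successor graph. So the cells of the hull form exactly the components containing marked cells. By (K4), each component is a finite directed cycle or a finite, one-way infinite or two-way infinite directed path. A zero can occur only at the start of a path. There are therefore countably many possibilities for the cells, including their marks.

The nodes of the hull are those on the trajectories of the nodes in $\bar a$. List these finitely many trajectories in turn. For each, specify the first step, if any, at which it stops or reaches a node already listed, and in the latter case specify that node. This determines the nodes and the next-node map, with countably many possibilities.

Finally, specify the labels and traces of the nodes in $\bar a$. By hypothesis there are countably many possibilities. These data determine all labels and moves in the hull, by induction along the trajectories. ∎

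**Lemma 10.**

*(a) If nodes $x\in N$ and $x'\in N'$ have incomparable traces, then $(N,x)$ and $(N',x')$ are incompatible.*

*(b) Suppose $I(x,c)$ holds in $N\in\mathcal K(\mathcal M)$, and $\sigma$ is a computation extending the trace of $x$. Then $N$ has an extension $N'\in\mathcal K(\mathcal M)$, with no new $I$-atoms, in which $x$ has trace $\sigma$. If $N$ and $\sigma$ are finite, so is $N'$.*

*Proof.* An embedding can only extend the trace of a node. This proves (a).

For (b), it suffices to extend a finite trace by one applicable instruction, and then iterate and take unions. Let $u$ be the last node of the trajectory. There is no move from $u$. Add the required move from $u$ to a new node, choosing its cells as follows.

For inc, use the successor of the relevant cell, creating a new cell if there is no successor. For dec, the cell has finite positive value, so it already has a predecessor, which we use. For zero, the cell is already a zero. All other cells stay unchanged. In every case (K1)–(K4) are preserved. ∎

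Starting from a single atom $I(x,c)$ with $x\ne c$, part (b) realizes every computation as a trace.

## 5. Proofs of Theorems 1 and 2

We use the following standard facts. For the first three see [R], and for the last see [M]. As usual, $W_e$ is the $e$th computably enumerable set.

- There is a uniformly computable sequence of trees $T_e\subseteq\mathbb N^{<\mathbb N}$ such that $\{e:T_e\text{ has no infinite branch}\}$ is $\Pi^1_1$-complete.
- The set $\{e:W_e\text{ is not cofinite}\}$ is $\Pi^0_3$-complete.
- Non-halting is $\Pi^0_1$-complete.
- From an index of a partial computable function $f:\mathbb N^2\to\mathbb N$, one can construct a deterministic counter program with the following behaviour. Start it with $n,m$ in counters $1,2$ and zero elsewhere. If $f(n,m)$ is defined, it reaches its exit state with $f(n,m)$ in counter $0$. Otherwise it runs forever.

Here *deterministic* means that each state other than the exit has either a single inc or skip instruction, or a dec and a zero instruction on the same counter.

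### 5.1. The machine $\mathcal M_f$

For such a function $f$, let $\mathcal M_f$ repeat the following *round*. The state $q_0$ is visited only between rounds.

1. Empty every counter except counter $0$, by decrementing it until it is zero. Then transfer counter $0$ to counter $1$, one unit at a time.
2. Enter a state $g$. At $g$, either increment counter $2$ and stay at $g$, or proceed to step 3.
3. Run the program for $f$. If it exits, return to $q_0$.

Thus a round starts with $n$ in counter $0$, guesses $m$, and replaces $n$ by $f(n,m)$. The only choices occur at $g$.

An *$f$-path* is an infinite sequence $(n_t)$ of natural numbers such that for each $t$ there is $m$ with $n_{t+1}=f(n_t,m)$.

**Lemma 11.** *If there is no $f$-path, then $\mathcal M_f$ has only countably many infinite runs.*

*Proof.* Consider an infinite run from any configuration. If it begins a round with an infinite counter, it never completes step 1. Otherwise step 1 puts the counters into the intended form. So if the run visits $q_0$ infinitely often, the values of counter $0$ at these visits form an $f$-path.

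Hence the run visits $q_0$ finitely often. It then passes from step 2 to step 3 only finitely often, so eventually it either stays at $g$ or avoids $g$. In the first case, its tail repeats one instruction. In the second, its tail is determined by a single configuration. There are only countably many finite initial segments and configurations. ∎

For any machine $\mathcal M$, let $\mathcal M^+$ be its *clocked* version. Add a new counter, and follow each instruction by an increment of that counter, using a new intermediate state. The infinite runs of the two machines correspond, apart from a possible initial clock instruction. So Lemma 11 also holds for $\mathcal M_f^+$. No computation of a clocked machine repeats a configuration.

### 5.2. Proof of Theorem 1

Fix a computable bijective enumeration $(s_n)$ of $\mathbb N^{<\mathbb N}$, with $s_0$ empty. Given $T$, put
$$f(n,m)=n'\quad\text{if}\quad s_{n'}=s_n{}^\frown\lfloor m/2\rfloor\in T,$$
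and leave $f(n,m)$ undefined otherwise. Let $\mathcal D_T$ be obtained by applying Theorem 4 to $\mathcal K(\mathcal M_f)$. Its members are connected.

If $T$ has no infinite branch, there is no $f$-path. By Lemmas 11 and 9, $\mathcal K(\mathcal M_f)$ has a weakly universal member. By Theorem 4(b), $\operatorname{Forb}(\mathcal D_T)$ has a strongly universal member.

Suppose $T$ has an infinite branch $(b_t)$. For each $\varepsilon\in2^{\mathbb N}$, guessing $2b_t+\varepsilon_t$ in round $t$ gives an infinite computation. These computations are distinct, so Lemma 10 gives $2^{\aleph_0}$ pairwise incompatible pointed members of $\mathcal K(\mathcal M_f)$. By Lemma 3, this class has no weakly universal member. By Theorem 4(b), neither does $\operatorname{Forb}(\mathcal D_T)$.

This proves $\Pi^1_1$-hardness of both problems. The upper bounds were proved in Section 2. ∎

### 5.3. Proof of Theorem 2(a)

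Given $e$, put
$$f(0,m)=m+1,\qquad f(n,m)=n+1\quad\text{if }n\ge1\text{ and }n\in W_e,$$
and leave $f$ undefined otherwise. There is an $f$-path exactly when $W_e$ is cofinite. Let $\mathcal G_e$ be the graph class obtained from $\mathcal K(\mathcal M_f^+)$ by Theorem 4.

If $W_e$ is not cofinite, then $\mathcal G_e$ has a strongly universal member, as above. By Lemma 3 it has WAP, so it has a generic member.

Suppose instead that $W_e$ contains all $n\ge n_0$, where $n_0\ge1$. Let $\rho$ be the computation consisting of one round with guess $n_0-1$. In every later round, the program for $f$ exits whatever number is guessed. Hence every finite computation extending $\rho$ can be continued to $g$, and so has two incomparable finite extensions.

By Lemma 10, choose a finite pointed member $(N,x)$ in which $I(x,c)$ holds and $x$ has trace $\rho$. In any finite extension $(N',x)$, the trace of $x$ extends $\rho$. This trace is finite, since a repeated node would give a repeated configuration. By Lemma 10, $(N',x)$ has two incompatible finite extensions.

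Thus $(N,x)$ has no settled extension. By Theorem 4(c), $\mathcal G_e$ fails WAP for strong embeddings, so it has no generic member. This proves $\Pi^0_3$-hardness. ∎

### 5.4. Proof of Theorem 2(b)

Take a deterministic counter program started with all counters zero. At its exit state, add two skip instructions leading to different new states. Let $\mathcal M$ be the clocked version of the result.

Let $\mathcal K^1$ consist of the members of $\mathcal K(\mathcal M)$ with at most one $I$-atom. This requires finitely many further forbidden structures, some of them disconnected. We claim that $\mathcal K^1$ has JEP for weak embeddings exactly when the program does not halt.

If the program halts, there are two incomparable computations. By Lemma 10, realize them as the traces of $x\in N$ and $x'\in N'$, where the only $I$-atoms are $I(x,c)$ and $I(x',c')$. A joint embedding in $\mathcal K^1$ must identify $x$ with $x'$. This contradicts Lemma 10(a).

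If the program does not halt, every computation is an initial segment of one infinite computation $\sigma$. Let $N_1,N_2\in\mathcal K^1$. If either has no $I$-atom, their disjoint union lies in $\mathcal K^1$. Otherwise, let $I(x_i,c_i)$ be the $I$-atom of $N_i$. By Lemma 10(b), we may assume that both $x_i$ have trace $\sigma$.

The nodes on each trajectory are distinct, since no configuration repeats. The cells in the hull of $x_i$ form a path starting at the zero $c_i$. This path is infinite, because the clock is unbounded. All labels and moves in the hull are determined by $\sigma$, so the two diagrams are isomorphic. The union given by Lemma 8 identifies the two $I$-atoms and therefore lies in $\mathcal K^1$.

This proves the claim. Theorem 4(a) now gives $\Pi^0_1$-hardness for graphs. ∎

## 6. Odd cycles

For $k\ge4$ there is no universal $C_k$-free graph [CK]. Question 3 of [PT] asks whether there is a generic one for some $k>4$.

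**Proposition 12.** *For every odd $k\ge5$ there is a generic $C_k$-free graph.*

*Proof.* We verify WAP for strong embeddings. Let $A$ be a finite $C_k$-free graph. In an extension of $A$, an *ear* is a path of length $\ell$, where $2\le\ell<k$, with distinct endpoints $x,y\in A$ and interior outside $A$. Its *type* is $(\{x,y\},\ell)$.

For a set $F$ of types, form $A_F$ by adding $k$ ears of each type in $F$, all with disjoint new interiors. Choose $F$ maximal such that $A_F$ is $C_k$-free.

Let $B$ be a $C_k$-free extension of $A_F$. We claim that every ear $P$ in $B$ has its type in $F$. If its type $t$ is not in $F$, then $A_{F\cup\{t\}}$ contains a $k$-cycle using an added ear of type $t$. This cycle uses at most one added ear of each type, since two of the same type already form an even cycle. Replace the ear of type $t$ by $P$. Replace each other added ear by one of the $k$ added ears of its type whose interior avoids $P$. This gives a $k$-cycle in $B$, a contradiction.

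Now let $B,B'$ be finite $C_k$-free extensions of $A_F$, and glue them along $A$ only. A $k$-cycle in the result lies in neither $B$ nor $B'$, so it meets $A$ in at least two vertices. It therefore consists of edges of $A$ and ears in $B$ or $B'$. All these ears have types in $F$. Replacing them by distinct added ears gives a $k$-cycle in $A_F$, which is impossible. So $B$ and $B'$ amalgamate over $A$. ∎

## 7. What remains open

Our reductions use many forbidden graphs, so they do not settle the universality problem for a single forbidden graph. They also rely on infinite hulls, and do not settle whether $\aleph_0$-categoricity of the theory of existentially complete $\mathcal D$-free graphs, the sufficient condition for universality studied in [CSS], is decidable.
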